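\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The smallest complex hyperbolic 2-orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the complex hyperbolic $2$-orbifold of minimal volume,
proving a conjecture of Stover. It is unique and its volume is
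$\pi^{2}/108$. We deduce the sharp Hurwitz bound
$|\Aut(S)|\leq 288\,c_{2}(S)$ for all compact ball quotient surfaces.
Both results follow from a gap theorem, which identifies the
non-arithmetic lattice of smallest covolume in $\PU(2,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be the unit ball in $\cc^{2}$, with its metric of holomorphic
sectional curvature $-1$. Let $\Gamma$ be a lattice in $\PU(2,1)$,
possibly with torsion. The volume of the orbifold $B/\Gamma$ and its
orbifold Euler characteristic $e(\Gamma)$ are related by
\[
\Vol(B/\Gamma)=\frac{8\pi^{2}}{3}\,e(\Gamma).
\]

Siegel \cite{Siegel} found the smallest quotient of the hyperbolic
plane. The same problem for real hyperbolic $3$-space was solved by
Gehring, Marshall and Martin \cite{GM,MM}. In this work we solve it for
$B$.

Two cocompact lattices of Deligne and Mostow \cite{DM,Mostow} will play
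a role. We denote by $\Gamma_{12}$ and $\Gamma_{42}$ the lattices with
weights
\[
\tfrac{1}{12}(2,2,2,7,11)\quad\text{and}\quad\tfrac{1}{42}(7,7,7,29,34),
\]
where the three points of equal weight are unordered. The first is
arithmetic, with $e(\Gamma_{12})=1/288$. The second is non-arithmetic,
with $e(\Gamma_{42})=61/3528$. For these volumes see \cite{Sauter} and
\cite{McMullen}. Stover proved that $\Gamma_{12}$ is the unique
\emph{arithmetic} lattice of minimal covolume, and he conjectured that
arithmeticity can be dropped \cite[Conjecture 1.3]{Stover}. The
difficulty is that no classification of non-arithmetic lattices is
available. Our main technical result is a sharp lower bound on their
covolume.

\begin{theorem}\label{gap}
Let $\Gamma\subset\PU(2,1)$ be a non-arithmetic lattice. Then
$e(\Gamma)\geq 61/3528$, with equality if and only if $\Gamma$ is
conjugate to $\Gamma_{42}$.
\end{theorem}

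The strategy has a parallel in the work of G.~Di Cerbo and L.~F.~Di Cerbo
\cite{DD} on cusped manifolds. They show that a fixed multiple of the
boundary divisor can be subtracted from the log-canonical divisor $L$
without losing nefness. Their constant is universal because a sphere
needs three punctures to be hyperbolic. Expanding a self-intersection
then bounds the volume from below in terms of the boundary.

A compact orbifold has no boundary, but a non-arithmetic one has a
substitute: the ramification divisor $R$ of the period map of a Galois
conjugate of $\Gamma$. The divisor $L-R$ is nef and big. This follows
from a curvature argument and, unlike in \cite{DD}, does not need the
Cone Theorem. When the volume is small we show that $R$ is totally
geodesic. We then puncture each component of $R$ where it meets the
others, and hyperbolicity of the punctured curves leaves a single
configuration.

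Maps attached to Galois conjugates were used by Klingler
\cite{Klingler} and Yeung \cite{Yeung} to study the arithmeticity of
smooth ball quotients of Picard number one. For Deligne--Mostow lattices
they are the modular embeddings of Cohen and Wolfart \cite{CW}, whose
volumes were computed by Kappes and M\"oller \cite{KM} and by McMullen
\cite{McMullen}. Their behavior along totally geodesic subvarieties is
studied in \cite{BU}, \cite{Stover2} and \cite{HZ}. For a general
lattice we rely on the integrality and Hodge-theoretic results of Baldi
and Ullmo \cite{BU} and of Bader, Fisher, Miller and Stover \cite{BFMS}.

The first application of Theorem \ref{gap} is Stover's conjecture.

\begin{theorem}\label{minimal}
Let $\Gamma\subset\PU(2,1)$ be a lattice. Then
\[
\Vol(B/\Gamma)\geq\frac{\pi^{2}}{108},
\]
with equality if and only if $\Gamma$ is conjugate to $\Gamma_{12}$.
\end{theorem}

To our knowledge, the best previous bound for compact orbifolds was
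$\pi^{2}/1944$. It was derived in \cite{Stover} from the work of Xiao
\cite{Xiao}, and it improved a bound of Adeboye and Wei \cite{AW}.

The second application is the analogue, for ball quotient surfaces, of
the bound $84(g-1)$ of Hurwitz.

\begin{theorem}\label{hurwitz}
Let $S$ be a smooth compact quotient of $B$. Then
\[
|\Aut(S)|\leq 288\,c_{2}(S)=96\,K_{S}^{2},
\]
with equality if and only if $S/\Aut(S)$ is the orbifold
$B/\Gamma_{12}$. If $S$ is non-arithmetic, then
$|\Aut(S)|\leq\frac{3528}{61}\,c_{2}(S)$. Each bound is attained by
infinitely many surfaces.
\end{theorem}

The first assertion is Conjecture 2.3 of \cite{Stover}. It was known for
arithmetic $S$, and with the constant $5184$ in place of $288$ for
arbitrary $S$.

Theorem \ref{gap} is proved in Section \ref{sgap}, and Theorems
\ref{minimal} and \ref{hurwitz} in Section \ref{sapp}.

\subsection{Preliminaries}

We view $B\subset\pp(\cc^{3})$ as the set of negative lines for a
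Hermitian form of signature $(2,1)$. Given a lattice $\Gamma$, we choose
a torsion-free normal subgroup $\Gamma_{0}$ of finite index whose
parabolic elements are unipotent \cite{Hummel}. We are free to shrink
$\Gamma_{0}$. Put $G=\Gamma/\Gamma_{0}$ and $X^{o}=B/\Gamma_{0}$.

The surface $X^{o}$ is the complement of a finite set in a normal
projective surface, and it has a smooth toroidal compactification
$(X,D)$, see \cite{Mok}. If $\Gamma$ is cocompact, then $D=0$. The
divisor $L=K_{X}+D$ is nef and big. It is trivial on $D$ and positive on
all other curves. We normalize intersection numbers by
$(A\cdot A')=A\cdot A'/|G|$. The formula
$\Vol(X^{o})=\frac{8\pi^{2}}{9}L^{2}$, see \cite{DD}, then reads
\[
(L^{2})=3e(\Gamma).
\]

If $O$ is a compact hyperbolic orbifold curve, we write
$\delta=-\chi(O)>0$, and we denote by $q_{p}\geq1$ the order of a point
$p\in O$. Hyperbolicity will be used in the following form.

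\begin{lemma}\label{punct}
Let $p_{1},\dots,p_{n}$ be distinct points of $O$ and let
$\delta_{n}=\delta+\sum_{i}1/q_{p_{i}}$. Then
\[
\delta_{0}\geq\tfrac{1}{42},\qquad\delta_{1}\geq\tfrac16,\qquad
\delta_{2}\geq\tfrac12,\qquad\delta_{n}\geq n-2.
\]
If $\delta_{1}<1/4$, then $\delta_{1}=1/6$ and $O$ is the triangle
orbifold $(2,3,q_{p_{1}})$.
\end{lemma}

\begin{proof}
We have $\delta_{n}=2g-2+n+\sum(1-1/q_{p})$, where $g$ is the genus and
the sum runs over the remaining points. This number is positive. The
case $n=0$ is due to Hurwitz. If $n=1$, its two smallest positive values
are $1/6$ and $1/4$. They occur for $g=0$ and remaining orders $(2,3)$
and $(2,4)$ respectively. If $n=2$ and $g=0$, at least one cone point
remains. The other cases are clear.
\end{proof}

An automorphism $\sigma$ of the field $\cc$ acts on the entries of
vectors and matrices. The homomorphism $\gamma\mapsto\gamma^{\sigma}$
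from $\Gamma$ to $\PGL_{3}(\cc)$ is injective, and its image is Zariski
dense by Borel's density theorem. The induced bijection
$W\mapsto W^{\sigma}$ on subspaces of $\cc^{3}$ preserves dimensions and
inclusions, and $W$ is $\gamma$-invariant if and only if $W^{\sigma}$ is
$\gamma^{\sigma}$-invariant.

\section{A gap theorem}\label{sgap}

Throughout this section $\Gamma$ is a non-arithmetic lattice. Our
starting point is the following known result. It rests on the work of
Simpson \cite{Simpson} and of Esnault and Groechenig \cite{EG}. See
\cite[Theorems 1.3.1 and 2.3.1]{BU} and \cite{BFMS}, and
\cite[Section 2.2]{HZ} for this formulation.

\begin{theorem}\label{vhs}
The adjoint trace field of $\Gamma$ is totally real. There is
$\sigma\in\Aut(\cc)$, non-trivial on this field, with the following
property. For a suitable $\Gamma_{0}$, lifted to $\SU(2,1)$, the local
system on $X^{o}$ defined by $\gamma\mapsto\gamma^{\sigma}$ is not
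unitary and underlies a polarized complex variation of Hodge structure.
\end{theorem}

\subsection{A nef divisor}

We first show that the period map takes values in a ball and is
generically a local isomorphism.

\begin{proposition}\label{period}
For a suitable $\sigma$ as in Theorem \ref{vhs}, there are a
$\Gamma^{\sigma}$-invariant ball $B'\subset\pp^{2}$ and a holomorphic map
$f:B\to B'$ of generic rank two such that
$f\circ\gamma=\gamma^{\sigma}\circ f$ for all $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
The local system is irreducible and not unitary, so its Hodge numbers
are $(1,2)$, $(2,1)$ or $(1,1,1)$. Composing $\sigma$ with complex
conjugation reverses them. We may therefore assume that the smallest
non-zero step of the Hodge filtration is a line. It defines a holomorphic
map $f:B\to\pp^{2}$.

An irreducible local system on $X^{o}$ underlies at most one polarizable
variation, up to a shift of indices \cite[Proposition 1.13]{Deligne}.
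Hence $f$ is equivariant for the whole of $\Gamma$. In the case $(1,2)$,
the map $f$ takes values in the ball $B'$ defined by the polarization.
The polarization is unique up to a scalar, so $\Gamma^{\sigma}$ preserves
$B'$. In the case $(1,1,1)$, Griffiths transversality shows that $f$ has
rank at most one. It thus suffices to prove that $f$ has rank two
somewhere.

Suppose it does not. By Zariski density, $f(B)$ lies in no algebraic
curve. So near a general point $f$ is a submersion onto a germ of a plane
curve, which is neither a line nor a conic. We recall a classical fact,
see \cite[Section 1.4]{OT}. At a general point such a curve has a
parameter $t$, unique up to $t\mapsto\zeta t+t_{0}$ with $\zeta^{3}=1$,
and a lift $v(t)\in\cc^{3}$ satisfying
\[
v'''+\kappa v'+(\kappa'/2+1)v=0.
\]
The function $\kappa^{3}$ is a rational expression in the derivatives of
any parametrization, and it is invariant under reparametrizations and
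under $\PGL_{3}(\cc)$. Evaluating this expression on the derivatives of
$f$ along a general constant vector field, we obtain a
$\Gamma$-invariant meromorphic function $I$ on $B$.

If $I$ is constant, the equation has constant coefficients, and the
curve is an orbit of a one-parameter subgroup of $\PGL_{3}(\cc)$. By
analytic continuation, the space of $\xi\in\mathfrak{pgl}_{3}(\cc)$ such
that $\xi(f)\wedge df$ vanishes identically on $B$ is non-zero. This
space is $\Gamma^{\sigma}$-invariant, so it is all of
$\mathfrak{pgl}_{3}(\cc)$. This is absurd, since projective vector fields
span every tangent space of $\pp^{2}$.

If $I$ is not constant, it is a rational function on $X^{o}$ by Levi's
extension theorem. Let $x\in B$ be a general point. The irreducible
component through $x$ of a level set of $I$ is contracted by $f$, and it
covers an algebraic curve in $X^{o}$. An algebraic curve has no
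non-constant bounded holomorphic function, so this component is
stabilized by some $\gamma\neq1$ in $\Gamma_{0}$. Then $f(x)$ is fixed by
$\gamma^{\sigma}\neq1$. Thus $f$ maps an open set into a countable union
of lines, and hence maps $B$ into a line. This is again a contradiction.
\end{proof}

The Jacobian of $f$ is an invariant section of
$K_{B}\otimes f^{*}K_{B'}^{-1}$. Let $R$ be its divisor on $X^{o}$. It is
effective and $G$-invariant.

\begin{proposition}\label{nef}
The divisor $R$ is non-zero and has compact support in $X^{o}$. The
divisor $M=L-R$ on $X$ is nef and big.
\end{proposition}

\begin{proof}
Let $\omega$ and $\omega'$ be the curvature forms of the invariant
metrics on $K_{B}$ and $K_{B'}$. The Schwarz lemma gives
$f^{*}\omega'\leq\omega$. Put $\varphi=(f^{*}\omega')^{2}/\omega^{2}$.

We begin by studying $f$ at a cusp. Its stabilizer $N\subset\Gamma_{0}$
is a lattice in a Heisenberg group. The group $N^{\sigma}$ is unipotent,
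so it lies in the Heisenberg group of a point of $\partial B'$. Write
both balls as
\[
\{(z,w)\in\cc^{2}: u=\im z-|w|^{2}>0\},
\]
with Heisenberg translations
$(z,w)\mapsto(z+t+2i\bar\tau w+i|\tau|^{2},w+\tau)$, and write
$f=(f_{1},f_{2})$. The homomorphism $N\to N^{\sigma}$ acts on $\tau$ by a
real linear map $A$. Let $z\mapsto z+t_{0}$, $t_{0}>0$, generate the
center of $N$. A power of it is a commutator, so its image is
$z\mapsto z+\lambda t_{0}$ with $\lambda=\det A$. By injectivity,
$\lambda\neq0$.

Put $s=e^{2\pi iz/t_{0}}$, so that $(s,w)$ are local coordinates on $X$
with $D=\{s=0\}$. The function $\exp(2\pi if_{1}/(|\lambda|t_{0}))$ of
$(s,w)$ is bounded and has no zeros for $s\neq0$. Its winding number
around $s=0$ is the sign of $\lambda$. Hence $\lambda>0$ and this
function is $s$ times a unit. In other words, $f_{1}-\lambda z$ is
holomorphic across $s=0$. Since $|f_{2}|^{2}<\im f_{1}$, so is $f_{2}$.

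On $s=0$ we have $f_{2}(w+\tau)=f_{2}(w)+A\tau$ for $\tau$ in a lattice.
So $\partial f_{2}/\partial w$ is a constant $\beta$ there, and
$\lambda=|\beta|^{2}$. It follows that the Jacobian
$J=\partial(f_{1},f_{2})/\partial(z,w)$ extends across $s=0$ with value
$\lambda\beta\neq0$. Thus $R$ avoids a neighborhood of $D$. Moreover
$u\circ f=\lambda u+O(1)$, so that
$\varphi=|J|^{2}u^{3}/(u\circ f)^{3}$ tends to $1$ along $D$.

Suppose that $R=0$. Then
$\frac{i}{2\pi}\partial\bar\partial(-\log\varphi)=\omega-f^{*}\omega'\geq0$
on $X^{o}$. The function $-\log\varphi$ is non-negative and tends to zero
at the cusps, if there are any. By the maximum principle it is constant,
so $f^{*}\omega'=\omega$. Then $f$ is a projective transformation and
$\gamma^{\sigma}=f\gamma f^{-1}$ for all $\gamma$. This is impossible,
because $\sigma$ is non-trivial on the adjoint trace field.

On $X^{o}$ we have $M=f^{*}K_{B'}$, and the pulled back metric has
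curvature $f^{*}\omega'\geq0$. Near $D$ its local weight is
$-3\log u+O(1)$, which is bounded above. So it extends to a singular
metric on $M$ whose curvature is a positive current. Hence $M$ has
non-negative degree on every curve not contained in $D$. It has degree
zero on the components of $D$, so it is nef. The current is smooth and
strictly positive on an open set, so $M$ is big by \cite{Boucksom}.
\end{proof}

Expanding $L^{2}-M^{2}$, we obtain our basic inequality
\begin{equation}\label{basic}
3e(\Gamma)=(L^{2})>((L+M)\cdot R).
\end{equation}
For the rest of the section we assume that
\begin{equation}\label{small}
e(\Gamma)\leq\frac{5}{288}.
\end{equation}
Note that $61/3528<5/288$.

\begin{proposition}\label{geodesic}
Every component of $R$ is totally geodesic.
\end{proposition}

\begin{proof}
Suppose that a component $C_{0}$ is not. Fixed loci of isometries are
totally geodesic, so the stabilizer $G_{0}\subset G$ of $C_{0}$ acts
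faithfully on its normalization $\widetilde C_{0}$. Let
$O=\widetilde C_{0}/G_{0}$, and let $C\leq R$ be the sum of the distinct
$G$-translates of $C_{0}$. By \eqref{basic} and \eqref{small},
\[
(L\cdot C)+(M\cdot C)<(L^{2})<\frac1{19}.
\]
The Hodge index theorem gives
$(C^{2})\leq(L\cdot C)^{2}/(L^{2})\leq(L\cdot C)$. By adjunction,
\begin{equation}\label{adj}
\delta\leq(L\cdot C)+(C^{2})\leq2(L\cdot C)<\frac2{19}.
\end{equation}
So $O$ is one of the triangle orbifolds
\[
(2,4,5),\quad(2,4,6),\quad(2,5,5),\quad(3,3,4),\quad
(2,3,q)\ \text{ with }7\leq q\leq16.
\]

An equivariant line bundle on $\widetilde C_{0}$ has an invariant
meromorphic section. Hence $(L\cdot C)$ and $(M\cdot C)$ lie in
$\frac1l\zz$, where $l$ is the least common multiple of the three orders.
Since $0<(L\cdot C)<1/19$, this excludes $(2,4,6)$, $(2,5,5)$ and
$(3,3,4)$.

Next, let $v(t)\in\cc^{3}$ be a local lift of $\widetilde C_{0}$. The
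Wronskian $v\wedge v'\wedge v''\,dt^{3}$ defines an invariant section of
$K_{\widetilde C_{0}}^{3}\otimes L^{-1}$. It is non-zero because $C_{0}$
is not totally geodesic. Therefore
\[
3\delta-(L\cdot C)=\sum_{p\in O}\frac{n_{p}}{q_{p}}
\]
for some integers $n_{p}\geq0$. For $(2,4,5)$ we have $3\delta=3/20<1/5$.
So all $n_{p}$ vanish and $(L\cdot C)=3/20$, which is too large.

For $(2,3,q)$ we have $3\delta<1/3$, so only the point of order $q$
contributes, and $(L\cdot C)=(q-6-2n)/(2q)$ for an integer $n$. Since
$0<(L\cdot C)<1/19<1/q$, we find that $(L\cdot C)=1/(2q)$, with $q$ odd
and $q\geq11$. Now \eqref{adj} gives $q\leq12$, so $q=11$. Then
\[
(M\cdot C)<\frac1{19}-\frac1{22}<\frac1{66},
\]
which forces $(M\cdot C)=0$. On the other hand, \eqref{adj} gives
$(C^{2})\geq\frac5{66}-\frac1{22}>0$. Since $M^{2}>0$, this contradicts
the Hodge index theorem.
\end{proof}

\subsection{Critical lines}

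By Proposition \ref{geodesic}, the critical locus of $f$ is a locally
finite union of complex geodesics, which we call \emph{critical lines}.
Let $H=B\cap\pp(W_{H})$ be one of them and put $\ell_{H}=W_{H}^{\perp}$.
Its stabilizer $\Gamma_{H}\subset\Gamma$ acts cocompactly on $H$. Let
$m_{H}$ be the order of the kernel of this action, let $O_{H}$ be the
quotient orbifold of the effective action, and let
$\delta_{H}=-\chi(O_{H})$.

For a $\Gamma_{H}$-equivariant line bundle on $H$, let $\deg_{H}$ be its
degree on the curve $H/(\Gamma_{H}\cap\Gamma_{0})$, divided by the degree
of this curve over $O_{H}$. If $[H]$ denotes the reduced image of
$\Gamma H$ in $X$, then $(A\cdot[H])=\deg_{H}A/m_{H}$ for every
$G$-equivariant line bundle $A$. The bundles $K_{H}$, $K_{B}$ and the
normal bundle $N_{H}$ have the same curvature as $\oo(-2)$, $\oo(-3)$ and
$\oo(1)$. Thus
\[
\deg_{H}K_{H}=\delta_{H},\qquad\deg_{H}L=\tfrac32\delta_{H},\qquad
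\deg_{H}N_{H}=-\tfrac12\delta_{H}.
\]

\begin{lemma}\label{dichotomy}
Either $f$ maps $H$ to the point $\ell_{H}^{\sigma}$, or $f|_{H}$ is a
non-constant map to the complex geodesic
$Z_{H}=B'\cap\pp(W_{H}^{\sigma})$.
\end{lemma}

\begin{proof}
The only proper non-zero $\Gamma_{H}$-invariant subspaces of $\cc^{3}$
are $\ell_{H}$ and $W_{H}$. So the only ones for $\Gamma_{H}^{\sigma}$
are $\ell_{H}^{\sigma}$ and $W_{H}^{\sigma}$, and these must be
orthogonal complements for the form defining $B'$. Exactly one of them
meets $B'$, in a set $Z$.

Identify $B'$ with the unit ball so that $Z$ is linear, and let
$z^{\perp}$ be the component of $z$ orthogonal to $Z$. The function
$\psi=\log|z^{\perp}|^{2}-\log(1-|z|^{2})$ is invariant under the
stabilizer of $Z$, and it is strictly plurisubharmonic outside $Z$. If
$f(H)\not\subset Z$, then $\psi\circ f$ is a finite constant on $H$ by
the maximum principle, so $f|_{H}$ is constant. But whenever $f|_{H}$ is
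constant, its value is an invariant line, hence equals
$\ell_{H}^{\sigma}$. The lemma follows.
\end{proof}

\begin{definition}
A critical line is exceptional if $f$ contracts it, and ordinary
otherwise. A point is special if it lies on at least two critical lines.
A special point on an exceptional line is called a crossing.
\end{definition}

Since $\sigma$ is a bijection on subspaces, distinct ordinary lines $H$
have distinct $Z_{H}$, and distinct exceptional lines are disjoint. If an
exceptional line $E$ meets an ordinary line $H$, then
$\ell_{E}^{\sigma}\subset W_{H}^{\sigma}$. Hence $\ell_{E}\subset W_{H}$,
which means that $E$ and $H$ are orthogonal. So a crossing $p$ lies on
exactly two critical lines, an exceptional line $E$ and an ordinary line
$H$, and its stabilizer $\Gamma_{p}$ preserves both. We write $a=a_{p}$
for its order on $O_{E}$ and $b=b_{p}$ for its order on $O_{H}$. Then
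$\Gamma_{p}$ embeds in $\zz/a\times\zz/b$, and
\begin{equation}\label{orders}
|\Gamma_{p}|=m_{E}\,a=m_{H}\,b\ \text{ divides }\ ab,\qquad
m_{E}\leq b,\qquad m_{H}\leq a.
\end{equation}
Each $\Gamma$-orbit of crossings gives one point of $O_{E}$ and one point
of $O_{H}$.

Let $H$ be ordinary and $p\in H$. Take affine coordinates $(x,y)$ and
$(x',y')$, centered at $p$ and $f(p)$, with $H=\{y=0\}$ and
$Z_{H}=\{y'=0\}$. Write $f=(f_{1},y^{r+1}g)$ with $g(x,0)\not\equiv0$.
The Jacobian is
\[
y^{r}\big((r+1)g\,\partial_{x}f_{1}+O(y)\big).
\]
So $r=r_{H}\geq1$ is the multiplicity of $H$ in $R$. We put
\[
j_{p}=\ord_{0}f_{1}(x,0),\qquad c_{p}=\ord_{0}g(x,0).
\]
If $p$ is not special, then $j_{p}=1$ and $c_{p}=0$.

Let $E=\{x=0\}$ be exceptional. In the affine chart
$\operatorname{Hom}(\ell_{E}^{\sigma},W_{E}^{\sigma})$, write $f=x^{k}F$
with $F(0,y)\not\equiv0$ and $k=k_{E}\geq1$. The Jacobian is
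\[
x^{2k-1}\big(k\det(F,\partial_{y}F)+O(x)\big).
\]
The map $E\to\pp(W_{E}^{\sigma})$ defined by $F(0,y)$ is equivariant,
hence non-constant. So $E$ has multiplicity $2k-1$ in $R$.

\begin{lemma}\label{local}
Let $p$ be a special point of an ordinary line $H$, and let $r=r_{H}$.
\begin{enumerate}
\item If $p$ is a crossing with $E$ and $k=k_{E}$, then $j_{p}=c_{p}=k$.
Moreover, $r+1$ is prime to $a$, and $\gcd(a,b)$ divides $k+r+1$.
\item If $p$ is not a crossing, then $0\leq c_{p}\leq j_{p}-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v_{p},v_{E},v_{H}$ span $p,\ell_{E},\ell_{H}$. We use the
coordinates $[v_{p}+xv_{E}+yv_{H}]$ on $B$ and
$[v_{E}^{\sigma}+x'v_{p}^{\sigma}+y'v_{H}^{\sigma}]$ on $B'$. Then
\[
f=(x^{k}u_{1},\ x^{k}y^{r+1}u_{2})
\]
with $u_{1},u_{2}$ holomorphic. The Jacobian divided by $x^{2k-1}y^{r}$
takes the value $k(r+1)u_{1}u_{2}$ at $p$. No third critical line passes
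through $p$, so $u_{1}$ and $u_{2}$ are units. This gives
$j_{p}=c_{p}=k$.

An element $(x,y)\mapsto(\xi x,\eta y)$ of $\Gamma_{p}$ has conjugate
$(x',y')\mapsto(\sigma(\xi)^{-1}x',\sigma(\eta/\xi)y')$. Comparing lowest
order terms in the equivariance relation, we get
\[
\sigma(\xi)=\xi^{-k},\qquad\sigma(\eta)=\eta^{r+1}.
\]
Here $\xi$ runs over all $b$-th roots of unity and $\eta$ over all $a$-th
roots of unity. Both arithmetic assertions follow.

(2) All critical lines through $p$ are ordinary. Suppose first that there
are only two, $H$ and $H'$. Taking them and their images as axes, we have
$f=(x^{r'+1}u_{1},y^{r+1}u_{2})$ with $r'=r_{H'}$. As in (1), the
functions $u_{1}$ and $u_{2}$ are units. So $c_{p}=0$ and
$j_{p}=r'+1\geq2$.

Suppose now that there are at least three. Let $\vartheta$ be the
pull-back by $f$ of the Euler vector field
$x'\partial_{x'}+y'\partial_{y'}$ centered at $f(p)$. At a non-special
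point of $H$, the functions $f_{1}$ and $y\,g^{1/(r+1)}$ are local
coordinates. This shows that $\vartheta$ is holomorphic and tangent to
$H$ there. The same holds for the other lines through $p$, so
$\vartheta$ extends to $p$ by Hartogs' theorem. Being tangent to three
lines, it vanishes at $p$, and its linear part is a scalar $\alpha$. We
have
\[
\vartheta f_{1}=f_{1},\qquad
\vartheta g=\Big(1-(r+1)\frac{\vartheta y}{y}\Big)g.
\]
Restricting to $H$ and comparing lowest order terms gives
$\alpha j_{p}=1$ and $\alpha c_{p}=1-(r+1)\alpha$. Hence
$c_{p}=j_{p}-r-1\leq j_{p}-2$.
\end{proof}

For an ordinary line $H$, put $\delta'_{H}=\deg_{H}f^{*}K_{Z_{H}}>0$.
Then $\deg_{H}M=\frac32\delta'_{H}$ and
$\deg_{H}f^{*}N_{Z_{H}}=-\frac12\delta'_{H}$. At a crossing $p$, we write
$r_{p}$ for the multiplicity of the ordinary line through $p$.

\begin{lemma}\label{degrees}
For every exceptional line $E$ and every ordinary line $H$ we have
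\begin{align}
(k_{E}+1)\delta_{E}&=\sum_{\text{crossings }p\in O_{E}}\frac{r_{p}}{a_{p}},
\label{E}\\
\delta_{H}-\delta'_{H}&=\sum_{p\in O_{H}}\frac{j_{p}-1}{q_{p}},\label{H1}\\
(r_{H}+1)\delta_{H}-\delta'_{H}&=2\sum_{p\in O_{H}}\frac{c_{p}}{q_{p}}.
\label{H2}
\end{align}
In particular, every critical line contains a crossing.
\end{lemma}

\begin{proof}
Each identity counts the zeros of an invariant section. For \eqref{E} it
is the leading coefficient of the Jacobian along $E$. This is a section
of $L\otimes M^{-1}\otimes N_{E}^{-(2k_{E}-1)}$, and $\deg_{E}M=0$. For
\eqref{H1} it is the differential of $f|_{H}$. For \eqref{H2} it is the
section $g(x,0)$ of $N_{H}^{-(r_{H}+1)}\otimes f^{*}N_{Z_{H}}$.

By \eqref{E}, the line $E$ contains a crossing. If $H$ contained none, we
would have $c_{p}\leq j_{p}-1$ everywhere on $H$. Then \eqref{H1} and
\eqref{H2} would give $(r_{H}-1)\delta_{H}+\delta'_{H}\leq0$, which is
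false.
\end{proof}

\subsection{Counting special points}

Put $\Sigma=\frac23((L+M)\cdot R)$. Summing over $\Gamma$-orbits of
critical lines, and using \eqref{basic} and \eqref{small}, we have
\begin{equation}\label{sigma}
\Sigma=\sum_{H\text{ ordinary}}\frac{r_{H}(\delta_{H}+\delta'_{H})}{m_{H}}
+\sum_{E\text{ exceptional}}\frac{(2k_{E}-1)\delta_{E}}{m_{E}}
<\frac5{144}.
\end{equation}
Let $U_{H}$ be the set of crossings in $O_{H}$. We substitute \eqref{E}
in the second sum. Since $(2k-1)/(k+1)\geq1/2$ and $m_{E}\leq b_{p}$, we
obtain
\begin{equation}\label{star}
\Sigma\geq\sum_{H\text{ ordinary}}r_{H}
\bigg(\frac{\delta_{H}+\delta'_{H}}{m_{H}}
+\sum_{p\in U_{H}}\frac1{2a_{p}b_{p}}\bigg).
\end{equation}
For $U\subset U_{H}$ we put
\[
\mu(U)=\delta_{H}+\delta'_{H}+\sum_{p\in U}\frac1{2b_{p}}.
\]

\begin{lemma}\label{oneE}
If $E$ is exceptional, then $O_{E}$ contains exactly one crossing.
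\end{lemma}

\begin{proof}
We claim that $\mu(U)\geq|U|/9$ for every ordinary $H$ and every
$U\subset U_{H}$. If $|U|\geq2$, Lemma \ref{punct} gives
$2\mu(U)\geq|U|/4$. If $|U|=1$, it gives
\[
\mu(U)\geq\tfrac1{12}+\tfrac12\delta_{H}+\delta'_{H}.
\]
When $\delta'_{H}=\delta_{H}$, this is at least
$\frac1{12}+\frac1{28}>\frac19$. Otherwise \eqref{H1} provides a point
$p$ with $\delta_{H}>1/q_{p}$. Then $\delta_{H}>1/12$ by Lemma
\ref{punct}, and $\mu(U)>1/8$. The claim is proved.

Apply it to the set $U$ of those $p\in U_{H}$ with $1/(2b_{p})<1/9$.
Since $m_{H}\leq a_{p}$, we get
\[
\frac{\delta_{H}+\delta'_{H}}{m_{H}}\geq
\sum_{p\in U}\frac1{a_{p}}\Big(\frac19-\frac1{2b_{p}}\Big)\geq
\sum_{p\in U_{H}}\frac1{a_{p}}\Big(\frac19-\frac1{2b_{p}}\Big).
\]
By \eqref{star}, the sum of $r_{p}/a_{p}$ over all orbits of crossings is
therefore at most $9\Sigma<1/3$. It follows from \eqref{E} that
$\delta_{E}<1/6$, and that
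$\delta_{E}+\sum1/a_{p}<1/2$, where the sum runs over the crossings in
$O_{E}$. By Lemma \ref{punct} there is at most one.
\end{proof}

To each crossing we attach the quadruple $(k,r,a,b)$. By Lemmas
\ref{oneE} and \ref{punct},
\begin{equation}\label{abound}
\delta_{E}=\frac{r}{(k+1)a},\qquad a\leq\frac{6(k+r+1)}{k+1}.
\end{equation}
If $r\geq2$, this gives $r/a\geq1/6$. If $r=1$, then $a$ is odd by Lemma
\ref{local}. In that case $a\leq9$, with equality only if $k=1$. Hence
\begin{equation}\label{seventh}
r/a\geq1/7\quad\text{unless}\quad(k,r,a)=(1,1,9).
\end{equation}

\begin{lemma}\label{oneH}
If $H$ is ordinary, then $O_{H}$ contains exactly one special point.
\end{lemma}

\begin{proof}
Suppose there are at least two. We drop the subscript $H$ and write
$\mu=\mu(U_{H})$. By \eqref{H1} and Lemma \ref{local}, the sum of
$1/q_{p}$ over the special points which are not crossings is less than
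$\delta$. Therefore
\[
2\mu>\delta+\sum_{p\text{ special}}\frac1{q_{p}}.
\]
By Lemma \ref{punct} we have $\mu>1/4$, and $\mu>1/2$ if there are three
or more special points. On the other hand, \eqref{star} gives
$\Sigma\geq\mu\cdot\min_{p\in U_{H}}r/a_{p}$. Since $1/28>5/144$, it
follows from \eqref{seventh} that $r=1$, that some crossing on $H$ has
$k=1$ and $a=9$, and that
\[
\mu\leq9\Sigma<\frac5{16}.
\]
So there are exactly two special points. One is this crossing, of order
$b$ on $O_{H}$. Let the other have order $q$ and invariants $j,c$.
Equations \eqref{H1} and \eqref{H2} and Lemma \ref{punct} give
\[
\delta'=\frac2b-\frac{2(j-1-c)}{q},\qquad
\delta\geq\frac1b+\frac{\delta'}2,\qquad
\delta\geq\frac12-\frac1b-\frac1q.
\]

If the second point is a crossing, then $j=c$ and
$\mu\geq\delta+\delta'\geq1/2$, which is impossible. So $j-1-c\geq1$.
Since $\delta'>0$, we get $q>b$ and $\delta'\geq2/(bq)$. Now
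\[
\frac5{16}>\mu\geq\frac32\Big(\frac1b+\frac2{bq}\Big)
\]
excludes $b\leq4$ and $(b,q)=(5,6)$. Hence $b\geq5$ and $q\geq7$. But
then
\[
\mu\geq\frac12-\frac1{2b}-\frac1q\Big(1-\frac2b\Big)
\geq\frac5{14}-\frac3{14b}\geq\frac{11}{35}>\frac5{16},
\]
a contradiction.
\end{proof}

The critical locus can now be described completely.

\begin{proposition}\label{config}
There are exactly two orbits of critical lines and one orbit of special
points. They are represented by orthogonal lines $H_{1}$, $H_{2}$ and
their common point $p$, where
\[
O_{H_{1}}=(2,3,7),\quad m_{H_{1}}=42,\qquad
O_{H_{2}}=(2,3,42),\quad m_{H_{2}}=7.
\]
The point $p$ has order $7$ on $O_{H_{1}}$ and order $42$ on $O_{H_{2}}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{degrees}, \ref{oneE} and \ref{oneH}, the orbits of
critical lines split into pairs $(E,H)$, one pair for each orbit of
crossings. There is at least one pair, since $R\neq0$. Fix one, with
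crossing $p$. Equations \eqref{H1} and \eqref{H2} and Lemma \ref{punct}
give
\begin{equation}\label{bbound}
\delta_{H}=\frac{k+1}{rb},\qquad
\delta'_{H}=\delta_{H}-\frac{k-1}b,\qquad
b\leq\frac{6(k+r+1)}r.
\end{equation}
By \eqref{orders} and \eqref{abound}, the pair contributes
$\Phi/|\Gamma_{p}|$ to $\Sigma$, where
\[
\Phi=2(k+1)-r(k-1)+r\,\frac{2k-1}{k+1}.
\]
Hence \eqref{sigma} requires
\begin{equation}\label{need}
\frac{ab}{\Phi}\geq\frac{|\Gamma_{p}|}{\Phi}>\frac{144}5.
\end{equation}
The inequality $\delta'_{H}>0$ reads $r(k-1)<k+1$. This leaves four
cases.

\emph{Case $k=r=2$.} Here $\Phi=6$, $a\leq10$ and $b\leq15$,
contradicting \eqref{need}.

\emph{Case $k=r=1$.} Here $\Phi=9/2$ and $b\leq18$, while $a\leq9$ is
odd. So \eqref{need} forces $a=9$ and $b\geq15$. Then
$\delta_{H}+1/b=3/b<1/4$, and Lemma \ref{punct} gives $b=18$. But
$\gcd(a,b)=9$ does not divide $k+r+1=3$, contradicting Lemma
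\ref{local}.

\emph{Case $k=1$, $r\geq2$.} Here $\Phi=(r+8)/2$, $a\leq3(r+2)$ and
$b\leq6+12/r$. Thus
\[
\frac{ab}\Phi\leq\frac{6b(r+2)}{r+8}\leq\frac{36(r+2)^{2}}{r(r+8)}.
\]
The last term is at most $144/5$ for $2\leq r\leq10$. The middle term is
at most $144/5$ for $r=11$, where $b\leq7$, and for $13\leq r\leq22$,
where $b\leq6$. The same holds for $r\geq23$, where
$\delta_{H}\geq1/42$ gives $b\leq3$. So $r=12$. Then $\Phi=10$,
$a\leq42$, $b\leq7$ and $ab>288$. We conclude that
\[
(k,r,a,b)=(1,12,42,7).
\]

\emph{Case $k\geq2$, $r=1$.} Here $\Phi\geq k+4$ and $b\leq6(k+2)$, while
$a\leq7$ is odd. Thus $ab/\Phi\leq6a(k+2)/(k+4)$, which excludes
$a\leq3$. It also excludes $a=5$, because $\delta_{E}\geq1/42$ then gives
$k\leq7$. So $a=7$ and $\delta_{E}+1/7\leq4/21<1/4$. Lemma \ref{punct}
gives $\delta_{E}=1/42$, that is, $k=5$. Now $\Phi=19/2$, and
\eqref{need} forces $b\geq40$. Then $\delta_{H}+1/b=7/b<1/4$, so $b=42$
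by Lemma \ref{punct}. We conclude that
\[
(k,r,a,b)=(5,1,7,42).
\]

In both surviving cases $\delta_{E}+1/a=\delta_{H}+1/b=1/6$. So
$O_{E}=(2,3,a)$ and $O_{H}=(2,3,b)$. The order of $\Gamma_{p}$ divides
$ab=294$ and exceeds $147$ by \eqref{need}. So it equals $294$, which
gives $m_{E}=b$ and $m_{H}=a$. Each pair contributes at least $19/588$ to
$\Sigma$, so there is only one. The two cases give the same
configuration, and they differ only in which of the two lines is
contracted.
\end{proof}

To recover $\Gamma$ from this configuration we use the following case of
the weak Lefschetz theorem of \cite{Nori}.

\begin{theorem}[Nori]\label{nori}
Let $X$ be a smooth projective surface and let $X^{o}\subset X$ be a
Zariski open subset. Let $A$ be an effective divisor with connected
support contained in $X^{o}$, and suppose that $\oo_{X}(A)|_{A}$ is
ample. Then the image of $\pi_{1}(\operatorname{Supp}A)$ in
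$\pi_{1}(X^{o})$ has finite index.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{gap}]
The lattice $\Gamma_{42}$ is non-arithmetic and satisfies \eqref{small}.
It therefore suffices to show that a non-arithmetic lattice $\Gamma$
satisfying \eqref{small} is unique up to conjugation. Let $H_{1}$,
$H_{2}$ and $p$ be as in Proposition \ref{config}, and let $\Lambda$ be
the group generated by $\Gamma_{H_{1}}$ and $\Gamma_{H_{2}}$.

We first prove that $\Lambda=\Gamma$. The group $\Gamma_{H_{i}}$ is
transitive on the special points of $H_{i}$. So $\Lambda$ is the
stabilizer of the connected component of the critical locus containing
$p$, and $\Gamma$ permutes the connected components transitively.
Distinct lines in the same orbit are disjoint, and hence
\[
([H_{1}]^{2})=-\frac1{3528},\qquad
([H_{2}]^{2})=-\frac{36}{3528},\qquad
([H_{1}]\cdot[H_{2}])=\frac1{|\Gamma_{p}|}=\frac{12}{3528}.
\]
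The $G$-invariant divisor $A=4[H_{1}]+[H_{2}]$ thus has positive degree
on each of its components. By the Hodge index theorem its support is
connected, whatever the choice of $\Gamma_{0}$. Theorem \ref{nori} shows
that $\Lambda$ has finite index in $\Gamma$. We may then choose
$\Gamma_{0}\subset\Lambda$. For this choice the support of $A$ has
$[\Gamma:\Lambda]$ connected components, so $\Lambda=\Gamma$.

It remains to see that the pair $(\Gamma_{H_{1}},\Gamma_{H_{2}})$ is
unique up to conjugation. Move $p$ to the origin and $H_{1},H_{2}$ to the
coordinate axes. The image $T_{i}$ of $\Gamma_{H_{i}}$ in $\Aut(H_{i})$
is a triangle group of known signature, with a vertex of maximal order at
$p$. It is determined up to a rotation of $H_{i}$ about $p$. Diagonal
matrices rotate the two axes independently, so we may fix both $T_{1}$
and $T_{2}$. The group $\Gamma_{p}$ is also determined, since it is
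generated by the complex reflections of order $42$ in $H_{1}$ and of
order $7$ in $H_{2}$.

The stabilizer of $H_{i}$ in $\PU(2,1)$ is a central extension of
$\Aut(H_{i})$ by the circle of complex reflections in $H_{i}$. Two
candidates for $\Gamma_{H_{i}}$ have the same image $T_{i}$, and they
meet this circle in the same subgroup, of order $m_{H_{i}}$. So they
differ by a character of $T_{i}$ with values in the quotient circle. Both
contain $\Gamma_{p}$, so the character is trivial on the stabilizer of
$p$ in $T_{i}$. This stabilizer normally generates $T_{i}$, because the
group $\langle x,y\mid x^{2},y^{3},xy\rangle$ is trivial. Hence the two
candidates coincide.
\end{proof}

\begin{remark}
The outcome of Proposition \ref{config} can be compared with the
hypergeometric description of $\Gamma_{42}$. The two surviving quadruples
give $\Sigma=57/1764$ and $\Sigma=60/1764$, while
$2e(\Gamma_{42})=61/1764$. They therefore leave $(M^{2})/(L^{2})=4/61$
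and $1/61$. By the Gauss--Bonnet formula of \cite{McMullen}, these are
exactly the relative volumes of the Galois conjugate weights
$\frac1{42}(7,7,7,23,40)$ and $\frac1{42}(7,7,7,41,22)$.
\end{remark}

\section{Applications}\label{sapp}

We now derive Theorems \ref{minimal} and \ref{hurwitz} from the gap
theorem.

\subsection{The minimal volume}

The arithmetic case was settled in \cite[Theorem 1.2]{Stover} by means of
Prasad's volume formula.

\begin{theorem}[Stover]\label{arith}
Let $\Gamma\subset\PU(2,1)$ be an arithmetic lattice. Then
$e(\Gamma)\geq1/288$, with equality if and only if $B/\Gamma$ is the
orbifold $B/\Gamma_{12}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{minimal}]
Suppose that $\Vol(B/\Gamma)\leq\pi^{2}/108$, that is,
$e(\Gamma)\leq1/288$. Since $1/288<61/3528$, the lattice $\Gamma$ is
arithmetic by Theorem \ref{gap}. By Theorem \ref{arith} it is conjugate
to $\Gamma_{12}$, whose covolume is exactly $\pi^{2}/108$.
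\end{proof}

\subsection{Bounds on the number of automorphisms}

As in the case of curves, a lower bound on the volume of orbifolds is an
upper bound on the number of automorphisms.

\begin{proof}[Proof of Theorem \ref{hurwitz}]
Write $S=B/\Pi$ with $\Pi$ torsion-free, and let $\Gamma$ be the
normalizer of $\Pi$ in $\PU(2,1)$. Then $\Gamma/\Pi=\Aut(S)$ is finite,
so $\Gamma$ is a lattice, and
\[
K_{S}^{2}=3c_{2}(S),\qquad c_{2}(S)=|\Aut(S)|\,e(\Gamma).
\]
The first bound and its case of equality follow from Theorem
\ref{minimal}. If $\Pi$ is non-arithmetic then so is $\Gamma$, and the
second bound follows from Theorem \ref{gap}.

By Selberg's lemma and residual finiteness, the cocompact lattices
$\Gamma_{12}$ and $\Gamma_{42}$ have torsion-free normal subgroups of
arbitrarily large finite index. The corresponding surfaces attain the two
bounds.
\end{proof}

\end{document}
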